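\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Br}{\mathrm{Br}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\module}{mod}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}

\title{On the contact mapping class groups of Brieskorn spheres}
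\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed braid groups
in the contact mapping class groups
of Stein fillable spheres
of every odd dimension greater than three,
as smoothly and formally trivial classes.
The classes are detected
by the part of the wrapped Fukaya category of a Milnor fiber
which survives at infinity.
\end{abstract}

\maketitle

\section{Braids from stable Fukaya categories}

All categories below are $\bZ$-graded and linear over $\bC$,
and all contactomorphisms preserve coorientations.
Let $(\Sigma,\xi)$ be a closed contact manifold,
and $\cJ$ be the space of almost contact structures on $\Sigma$.
A contact mapping class is \emph{formally trivial}
if it lies in the kernel of the natural homomorphism
\begin{align} \label{eq:formal}
\pi_0 \Cont(\Sigma,\xi) \to \pi_1 \left( \cJ /\!\!/ \Diff^+(\Sigma), \xi \right)
\end{align}
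to the fundamental group of the homotopy quotient.
Such a class is smoothly isotopic to the identity.
We write $\Br_m$ for the braid group on $m$ strands.

\begin{theorem} \label{th:main}
For any $n \ge 2$ and $m \ge 2$,
there is a Stein fillable contact structure $\xi$
on the standard smooth sphere $S^{2n+1}$
such that $\Br_m$ embeds in the group of formally trivial classes
in $\pi_0 \Cont(S^{2n+1},\xi)$.
\end{theorem}

The spheres are links of singularities.
Let $a \ge 4$ and $p_1,\ldots,p_n \ge 3$ be pairwise coprime integers,
and $\cP$ be the space of binary forms $f(x,y)$ of degree $a$
which are monic in $x$ and have no multiple factor.
The fundamental group of $\cP$ at $f_0 \coloneqq x^a+y^a$ is $\Br_a$.
The links
\begin{align}
\Sigma_f \coloneqq g_f^{-1}(0) \cap S^{2n+3},
\qquad
g_f \coloneqq f(x,y) + z_1^{p_1} + \cdots + z_n^{p_n}
\end{align}
form a bundle of contact manifolds over $\cP$,
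whose fiber over $f_0$ is the Brieskorn manifold
$\Sigma \coloneqq \Sigma(a,a,p_1,\ldots,p_n)$.
Gray stability gives the monodromy
\begin{align}
\kappa \colon \Br_a \to \pi_0 \Cont(\Sigma).
\end{align}
Let $\Br_{a-2} \subset \Br_a$ be the subgroup
of braids supported in a disk containing $a-2$ of the roots.

\begin{theorem} \label{th:monodromy}
If $n \ge 2$ and $p \coloneqq \min_j p_j$
exceeds a constant depending only on $a$ and $n$,
then $\kappa$ is injective on $\Br_{a-2}$.
\end{theorem}

Non-trivial but smoothly trivial contact mapping classes
in all dimensions are constructed in \cite{MN},
and classes of infinite order in \cite{Gir},
on manifolds which are not simply connected.
Formally trivial free abelian subgroups
for connected sums of 3-manifolds are found in \cite{FM}.
The closest result to Theorem \ref{th:main} is \cite{LZ},
which carries the braid group actions of \cite{KS}
over to an open contact manifold,
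the product of a Milnor fiber of type $A$ and a circle.
To our knowledge,
it was open whether a contact sphere
can have a formally trivial class of infinite order,
and whether its contact mapping class group
can contain a non-abelian free group.
By Theorem \ref{th:main} and \cite{KK},
every right-angled Artin group occurs as a subgroup,
already for $S^5$.
Our $\xi$ depends on $m$,
and we prove nothing about the standard contact structure.

The guiding idea is taken from \cite{Ued}.
When the contact boundary of a Milnor fiber $U$ has a periodic Reeb flow,
morphisms in the stable Fukaya category $\cW(U)/\cF(U)$
should be read off from intersections in the orbit space of this flow,
and large exponents exclude corrections for degree reasons.
This is used in \cite{Ued} to compute the Fukaya category of the orbit space.
We use it in the opposite direction,
to show that an automorphism of $U$ is non-trivial on the boundary.
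The theorem of \cite{Ued} is not needed.
Growth rates of Floer groups as invariants go back to \cite{Sei08b},
and cluster categories also appear
in the study of symplectic monodromy in \cite{KSW}.

Set
\begin{align}
h \coloneqq a p_1 \cdots p_n,
\qquad
d_0 \coloneqq h \Big( 1 - \frac{2}{a} - \sum_{j=1}^n \frac{1}{p_j} \Big),
\qquad
\lambda \coloneqq \frac{2 d_0}{h}.
\end{align}
We assume $p \ge 4n$ from now on,
so that $\lambda \ge 1/2$.
Let $U$ be the completed Milnor fiber of $g_{f_0}$,
and $\cW(U)$ be its idempotent-complete pretriangulated wrapped Fukaya category.
The manifold $U$ is homotopy equivalent to a bouquet of spheres
of dimension $n+1 \ge 3$,
so there is no choice of grading or background class to be made.

A loop representing $\beta \in \Br_a$
gives a loop of Liouville domains
$g_f^{-1}(\epsilon) \cap B^{2n+4}$ for small $\epsilon > 0$.
Its monodromy is an exact symplectomorphism $\varphi_\beta$ of $U$
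which is cylindrical at infinity
(cf.~\cite[Proposition 11.8]{CE}).
Letting $\epsilon$ go to zero,
one sees that the contactomorphism at infinity of $\varphi_\beta$
represents $\kappa(\beta)$.
We choose a graded lift,
so that $\varphi_\beta$ acts on $\cW(U)$.

For objects $M$ and $N$ of $\cW(U)$, set
\begin{align}
\gamma(M,N) \coloneqq
\limsup_{R \to \infty} \frac{2 d_0}{R} \sum_{|j| \le R} \dim \Hom^j(M,N).
\end{align}
This number is invariant under shifts,
subadditive in exact triangles,
and does not increase on passing to summands.
It vanishes if $M$ or $N$ is a compact Lagrangian,
and is our measure for the size of a morphism space
in the stable Fukaya category.
We first show that
\begin{align} \label{eq:upper}
\sup_{\beta \in \ker \kappa} \gamma(\varphi_\beta M, N) < \infty
\end{align}
for any $M$ and $N$.

Since $M$ and $N$ are summands of finite twisted complexes,
it suffices to treat cylindrical exact Lagrangians $L$ and $L'$.
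The contact manifold $\Sigma$ has a contact form
whose Reeb flow is the circle action
with weights $(h/a,h/a,h/p_1,\ldots,h/p_n)$
(see e.g.~\cite{KvK}).
After a small cylindrical isotopy of $L'$,
the Legendrian $\partial L'$ is disjoint from $\partial L$
and transverse to the action map $S^1 \times \partial L \to \Sigma$.
All Reeb chords from $\partial L$ to $\partial L'$ are then non-degenerate,
and are obtained from a finite number $\nu$ of chords
by adding full turns of the circle action.
The residue volume form on $g_{f_0}^{-1}(0) \setminus \{0\}$ has weight $-d_0$.
As $\Sigma$ is simply connected,
this form defines the grading of $U$ at infinity.
Hence each full turn changes the degree of a chord
by the same integer $\pm 2 d_0$.

If $\kappa(\beta)=1$,
then a contact isotopy from the boundary value of $\varphi_\beta$ to the identity
extends to a cylindrical Hamiltonian isotopy of $U$.
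Therefore $\varphi_\beta L$ is isomorphic in $\cW(U)$
to a Lagrangian with boundary $\partial L$.
The wrapped Floer complex of this Lagrangian and $L'$
has one generator for each of the above chords,
and finitely many other generators.
It follows that
$\gamma(\varphi_\beta L, L') \le \nu$,
which proves \eqref{eq:upper}.

The lower bound for $\gamma$ comes from Picard--Lefschetz theory.
Let $(V_i)_{i=1}^\mu$ be a distinguished basis of vanishing cycles
in a Milnor fiber of complex dimension $d$.
Let $\cB$ be a strictly unital minimal model
of the full subcategory of the Fukaya category on these objects,
and $\cA \subset \cB$ be the directed subcategory.
The representable modules $(E_i)_{i=1}^\mu$
form a full exceptional collection in $\perf \cA$,
and the functor $\iota \coloneqq (-) \otimes_\cA \cB$ sends $E_i$ to $V_i$.
One has a quasi-isomorphism of $\cA$-bimodules
\begin{align} \label{eq:B/A}
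\cB/\cA \simeq \cA^\vee[-d]
\end{align}
by \cite{Sei12}.
Since $\bS \coloneqq (-) \otimes_\cA \cA^\vee$ is the Serre functor,
this gives an exact triangle
\begin{align} \label{eq:triangle}
\hom_\cA(X,Y) \to \hom_\cB(\iota X, \iota Y) \to \hom_\cA(Y,X)^\vee[-d]
\end{align}
for any $X, Y \in \perf \cA$.

The first arrow in \eqref{eq:triangle} is a quasi-isomorphism
if $(X,Y)$ is an exceptional pair.
Thus $\iota$ takes a mutation to a spherical twist,
which agrees on objects with the Dehn twist
by \cite[Corollary 17.17]{Sei08}.
By induction,
the Hurwitz action of any $\sigma \in \Br_\mu$
on distinguished bases and on exceptional collections
satisfies
\begin{align} \label{eq:Hurwitz}
(\sigma V)_i \simeq \iota (\sigma E)_i
\end{align}
up to shifts,
and $\iota$ identifies the full subcategory on $\sigma E$
with the directed category of $\sigma V$.

We apply this both to $U$ and to the curve $F \coloneqq f_0^{-1}(1)$.
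Morsify $g_{f_0}$ as
\begin{align}
f_0(x,y) + l_0(x,y) + \sum_{j=1}^n \big( z_j^{p_j} - \delta_j z_j \big),
\end{align}
where $l_0$ is linear.
The coefficients of the linear terms are small and of widely separated sizes,
those of $l_0$ being the smallest.
The critical values lie in small disjoint disks,
each containing a translate of the set of
$\ell \coloneqq (a-1)^2$ critical values of $f_0+l_0$.
We take the lexicographic system of vanishing paths of \cite{Gab},
which reaches each disk along $\ell$ parallel paths
and then follows a fixed distinguished system for $f_0+l_0$.
The resulting basis $(V_i)$ in $U$ is divided into consecutive \emph{blocks},
one for each disk.
Let $(v_\alpha)_{\alpha=1}^\ell$ be the basis in $F$
given by the fixed system,
and $\cA'$ be its directed category.
From now on, $\cA$ and $\cB$ refer to $(V_i)$.

Let $\fA_{q}$ be the graded category with objects $C_1,\ldots,C_q$
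whose morphisms are spanned by the identities
and one arrow $C_i \to C_{i+1}$ of degree one for each $i<q$.
The Thom--Sebastiani theorem of \cite{FU} gives
\begin{align} \label{eq:TS}
\cA \simeq \cA' \otimes \fA_{p_1-1} \otimes \cdots \otimes \fA_{p_n-1},
\qquad
\cA' \simeq \fA_{a-1} \otimes \fA_{a-1},
\end{align}
where a block is obtained by fixing an object of each $\fA_{p_j-1}$.
We identify $\perf \cA'$
with the subcategory of $\perf \cA$ generated by the first block,
via $X \mapsto X \otimes C_1 \otimes \cdots \otimes C_1$.
It contains the simple $\cA$-modules $s_1,\ldots,s_\ell$
at the objects of this block,
which form a full exceptional collection of $\perf \cA'$
in the reverse order.
Set $s \coloneqq \bigoplus_\alpha s_\alpha$.

The pairs $(f,l)$ such that $f+l$ has a degenerate critical point
or two equal critical values
form a proper algebraic subset of $\cP \times \bC^2$.
Hence any $\beta \in \Br_a$ lifts to a loop $(f_t,l_t)$
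in the complement of this subset,
and we may rescale all the $l_t$ to be as small as we like.
The critical values of $f_t+l_t$ trace a braid $\sigma' \in \Br_\ell$.
Dragging the vanishing paths along the loop
gives exact Lagrangian isotopies of vanishing cycles.
Therefore the monodromy $\psi_\beta$ of the family of curves $f_t^{-1}(1)$
sends $(v_\alpha)$ to $\sigma' v$,
and $\varphi_\beta$ sends $(V_i)$ to $\sigma V$,
where $\sigma$ acts as $\sigma'$ on every block.

Since $\varphi_\beta$ identifies the directed categories of $V$ and $\sigma V$,
it follows from \eqref{eq:Hurwitz}
that there is an autoequivalence $\Phi_\beta$ of $\perf \cA$ such that
\begin{align} \label{eq:Phi}
\iota \Phi_\beta E_i \simeq \varphi_\beta V_i,
\end{align}
and $\Phi_\beta E_i$ is a shift of $(\sigma E)_i$.
In particular, $\Phi_\beta$ preserves $\perf \cA'$.

Let $E$ be the sum of the $E_i$ in the first block,
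$\bS'$ be the Serre functor of $\perf \cA'$,
and $i(-,-)$ be the geometric intersection number in $F$.
The rank of the Floer cohomology of two non-isotopic essential exact curves
is their geometric intersection number
(cf.~\cite{dSRS}).
Applying \eqref{eq:triangle} and \eqref{eq:Hurwitz} to $F$,
one obtains
\begin{align} \label{eq:curves}
\sum_{\alpha,\alpha'} i(\psi_\beta v_\alpha, v_{\alpha'})
\le \dim \Hom^*(\Phi_\beta E, E \oplus \bS' E)
\le c_0 \dim \Hom^*(\Phi_\beta s, s).
\end{align}
The constant $c_0$ does not depend on $\beta$,
because $E$ and $\bS' E$ are built from the $s_\alpha$
by a fixed number of shifts and cones.

Our goal is now to find an object $S$ of $\cW(U)$ such that
\begin{align} \label{eq:lower}
\gamma(\varphi_\beta S, S) \ge \dim \Hom^*(\Phi_\beta s, s)
\quad \text{for all } \beta \in \Br_a.
\end{align}
Let $\module \cB$ be the dg category of $A_\infty$-modules over $\cB$
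with finite-dimensional total cohomology.
We use the Koszul duality of
\cite[Theorem 6.11]{LU22} (see also \cite[Section 4]{LU24}):
for a Brieskorn--Pham polynomial with $d_0 \ne 0$,
the restricted Yoneda functor is an equivalence
\begin{align} \label{eq:Koszul}
\cW(U) \simeq \module \cB.
\end{align}
We identify the two sides,
and write $\res \colon \module \cB \to \perf \cA$
for the restriction functor.
One has $\hom_\cB(\iota X, M) \simeq \hom_\cA(X, \res M)$.

Let $F^k \subset \hom_\cB(M,N)$ consist of the cochains
which vanish whenever fewer than $k$ of the inputs from $\cB$ lie outside $\cA$.
This is a complete decreasing filtration by subcomplexes,
compatible with composition.
Its $k$-th graded piece is the bar complex computing morphisms over $\cA$
from $\res M \otimes_\cA ((\cB/\cA)[1])^{\otimes_\cA k}$ to $\res N$.
By \eqref{eq:B/A} with $d=n+1$, one has
\begin{align} \label{eq:gr}
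\gr^k \hom_\cB(M,N) \simeq G^k(\res M, \res N),
\qquad
G^k(X,Y) \coloneqq \hom_\cA \big( \bS^k X[-kn], Y \big).
\end{align}
By completeness,
$H^j(F^k)$ vanishes if $H^j(\gr^{k'})$ vanishes for all $k' \ge k$.

We compute $G^k$ on $\perf \cA'$.
The category $\perf \fA_{q-1}$ is the derived category
of the linearly oriented quiver of type $A_{q-1}$,
with the $C_i$ as its simple modules.
Its Serre functor satisfies $\bS^q \simeq [q-2]$.
For $q \ge 3$,
the space $\Hom^*(\bS^k C_1, C_1)$ is one-dimensional and of degree $u(q-2)$
if $k = uq$ or $k = uq-1$ for an integer $u$,
and is zero otherwise.
Together with \eqref{eq:TS},
this shows that $G^k$ is acyclic on $\perf \cA'$
unless $k$ belongs to
\begin{align}
\cK \coloneqq
\{ k \ge 0 \mid k \equiv 0 \text{ or } {-1} \bmod p_j \text{ for every } j \},
\end{align}
in which case $G^k(X,Y)$ is a shift of $\hom_{\cA'}(\bS'^k X, Y)$.
One has $\bS'^a \simeq [2(a-2)]$,
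and $u(q-2)$ differs from $k(1-2/q)$ by less than one.
Hence there is a constant $c_1$ depending only on $a$ and $n$ such that
\begin{align} \label{eq:window}
H^j G^k(s,s) = 0 \quad \text{if } |j - \lambda k| > c_1.
\end{align}

Let $c_2 \ge 0$ be the maximum of $\sum_i |{\deg x_i} - 1|$
over composable sequences $(x_i)$ of non-zero homogeneous morphisms
between distinct objects $s_\alpha$ in the cohomology category.
Such a sequence has length less than $\ell$,
so that $c_2$ is finite and depends only on $a$.
The condition on $p$ in Theorem \ref{th:monodromy} is
\begin{align} \label{eq:large}
p \ge 4n
\quad \text{and} \quad
\frac{p-1}{2} > 2 c_1 + 2 c_2 + 2.
\end{align}
Any positive element of $\cK$ is at least $p-1$.
It follows from \eqref{eq:window} and \eqref{eq:large} that
\begin{align} \label{eq:gap}
H^j G^k(s,s) = 0
\quad \text{if } k \ge 1 \text{ and } j \le c_1 + 2 c_2 + 2.
\end{align}

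The $\cA$-module structure on $s_\alpha$ can be extended to a $\cB$-module structure
by induction on the number $k$ of inputs outside $\cA$.
Indeed, the obstruction at the $k$-th step lies in $H^2 G^k(s_\alpha,s_\alpha)$,
which vanishes by \eqref{eq:gap}.
Let $S_\alpha$ be such an extension,
and set $S \coloneqq \bigoplus_\alpha S_\alpha$.

By \eqref{eq:window} and \eqref{eq:gap},
the graded space $\Hom^*(S,S)$ is the sum of two parts.
The first is in degrees at most $c_1$,
and is mapped isomorphically to $\Hom^*(s,s)$ by $\res$.
The second is in degrees greater than $c_1+2c_2+2$.
Take a strictly unital minimal model of the full subcategory on the $S_\alpha$.
An $A_\infty$-product of non-identity morphisms in the first part
has degree at most $c_2+2$,
and hence lies in the first part again.
Thus the first part is an $A_\infty$-subcategory $\cD$,
and $\res$ is a quasi-isomorphism
from $\cD$ to the full subcategory on the $s_\alpha$.
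Passing to twisted complexes,
one obtains an exact functor
\begin{align}
\Lambda \colon \perf \cA' \simeq \perf \cD \to \module \cB
\end{align}
such that $\Lambda s_\alpha \simeq S_\alpha$
and $\res \Lambda X \simeq X$ for all $X$.

We claim that
\begin{align} \label{eq:lift}
\varphi_\beta S_\alpha \simeq \Lambda \Phi_\beta s_\alpha.
\end{align}
It follows from \eqref{eq:Phi} that
\begin{align}
\Hom^*(\Phi_\beta E_i, \res \varphi_\beta S_\alpha)
\cong \Hom^*(\varphi_\beta V_i, \varphi_\beta S_\alpha)
\cong \Hom^*(E_i, s_\alpha)
\end{align}
for all $i$.
A module over a directed category with one-dimensional cohomology
is determined by its degree and the object supporting it,
so that $\res \varphi_\beta S_\alpha \simeq \Phi_\beta s_\alpha$.
The two sides of \eqref{eq:lift} therefore have isomorphic restrictions to $\cA$.
Since an autoequivalence commutes with the Serre functor,
one has
\begin{align}
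H^1 G^k(\Phi_\beta s_\alpha, \Phi_\beta s_\alpha)
\cong H^1 G^k(s_\alpha, s_\alpha) = 0
\quad \text{for } k \ge 1
\end{align}
by \eqref{eq:gap}.
Hence $H^1(F^1)$ vanishes for the morphism complex between the two sides,
and the isomorphism over $\cA$ lifts to a closed morphism over $\cB$.
The lift is a quasi-isomorphism because its restriction is,
and \eqref{eq:lift} follows.

The next step is the one which needs $n \ge 2$.
Let $\cK_0 \subset \cK$ be the set of positive integers $k$ such that
\begin{align}
k \equiv 0 \bmod a p_1,
\qquad
k \equiv -1 \bmod p_2 \cdots p_n.
\end{align}
It is an arithmetic progression of step $h$.
If $k \in \cK_0$ and $k' \in \cK$,
then $k'-k$ is congruent to $0$ or $-1$ modulo $p_1$,
and to $0$ or $1$ modulo $p_2$.
Therefore
\begin{align} \label{eq:isolated}
k' = k \quad \text{or} \quad |k'-k| \ge p-1.
\end{align}
Since $a$ divides $k$, one also has
\begin{align} \label{eq:diagonal}
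G^k(X,Y) \simeq \hom_{\cA'}(X,Y)[-j_k]
\end{align}
for $k \in \cK_0$ and $X, Y \in \perf \cA'$,
where the integers $j_k$ satisfy $j_{k+h} = j_k + 2 d_0$.

The cohomology of $\Phi_\beta s$ may be spread over arbitrarily many degrees,
so we cannot compare degrees in $\hom_\cB(\Lambda \Phi_\beta s, S)$ directly.
Instead we regard $\cM \coloneqq \hom_\cB(S,S)$ as a bimodule over $\cD$,
filtered by the sub-bimodules $F^k$.
For $k \in \cK_0$, consider the connecting morphisms
\begin{align} \label{eq:connecting}
\cM/F^k \to F^k[1],
\qquad
\gr^k \to F^{k+1}[1]
\end{align}
in the derived category of $\cD$-bimodules.
By \eqref{eq:window}, \eqref{eq:large}, and \eqref{eq:isolated},
every degree in $H^*(F^k)$ exceeds every degree in $H^*(\cM/F^k)$
by at least $\lambda(p-1) - 2c_1 > 2c_2+2$.
The same holds for $H^*(F^{k+1})$ and $H^*(\gr^k)$.
Replace these bimodules by strictly unital minimal models.
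A component of a normalized bimodule morphism of degree one
has one input from the bimodule,
and a sequence of non-identity morphisms of $\cD$ on either side of it.
The degree of its output therefore exceeds that of the bimodule input
by at most $2c_2+1$.
Hence both morphisms in \eqref{eq:connecting} are zero.

They remain zero when evaluated on any pair $(X,Y)$ of twisted complexes over $\cD$.
The maps
\begin{align}
H^*(F^{k+1}) \to H^*(F^k) \to \Hom^*(\Lambda X, \Lambda Y)
\end{align}
for the complex $\hom_\cB(\Lambda X, \Lambda Y)$ are thus injective,
and the cokernel of the first one is $H^* G^k(X,Y)$.
Using \eqref{eq:diagonal}, one obtains
\begin{align}
\dim \Hom^j(\Lambda X, \Lambda Y)
\ge \sum_{k \in \cK_0} \dim \Hom^{j-j_k}(X,Y)
\end{align}
for every $j$.
As the $j_k$ form an arithmetic progression of step $2d_0$,
this implies
$\gamma(\Lambda X, \Lambda Y) \ge \dim \Hom^*(X,Y)$.
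Taking $X = \Phi_\beta s$ and $Y = s$,
and using \eqref{eq:lift},
one obtains \eqref{eq:lower}.

Combining \eqref{eq:upper}, \eqref{eq:curves}, and \eqref{eq:lower} gives
\begin{align} \label{eq:bounded}
\sup_{\beta \in \ker \kappa} \
\sum_{\alpha,\alpha'} i(\psi_\beta v_\alpha, v_{\alpha'}) < \infty.
\end{align}
To conclude, we check that the curves $v_\alpha$ fill the punctured surface $F$.
Put them in minimal position.
Their union is connected by \eqref{eq:TS},
and they generate $H_1(F)$.
A closed curve or a proper arc in their complement
thus has zero algebraic intersection with every class in $H_1(F)$.
Hence a component of the complement of a regular neighborhood of the union
has genus zero, one boundary circle, and at most one puncture,
as required.

There are only finitely many isotopy classes of curves
whose intersection numbers with a filling system are bounded by a given constant,
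and the stabilizer of a filling system is finite
(see e.g.~\cite{FaM}).
By \eqref{eq:bounded},
the image of $\ker \kappa$ in the mapping class group of $F$ is finite.

Let $\beta \in \Br_{a-2} \cap \ker \kappa$,
and take $e \ge 1$ such that $\psi_\beta^e$ is isotopic to the identity.
Let $P$ be the complement of the roots of $f_0$ in $\bP^1$.
The map $(x,y) \mapsto [x:y]$ is a finite unramified covering $F \to P$,
and $\psi_\beta$ is a lift of the mapping class of $P$ defined by $\beta$.
Hence the outer automorphism of $\pi_1(P)$ defined by $\beta^e$
has a representative which fixes the finite index subgroup $\pi_1(F)$ pointwise.
This representative is the identity,
since roots in a free group are unique.
Thus $\beta^e$ is trivial in the mapping class group of $P$.
The complement of the disk supporting $\Br_{a-2}$ contains two punctures,
so that $\Br_{a-2}$ injects into this group
by \cite[Theorem 3.18]{FaM}.
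Since braid groups are torsion-free,
one has $\beta=1$,
which proves Theorem \ref{th:monodromy}.

It remains to choose the exponents for Theorem \ref{th:main}.
Take an odd integer $a \ge \max \{ m+4, 7 \}$,
and distinct primes $p_1,\ldots,p_{n-1}$ greater than $a$
and large enough for \eqref{eq:large}.
Set
\begin{align}
T \coloneqq a p_1 \cdots p_{n-1},
\qquad
p_n \coloneqq uT+1,
\end{align}
where $u$ is a positive multiple of $8 |bP_{2n+2}|$.
Each of $p_1$ and $p_2$ is coprime to all the other exponents,
so that $\Sigma$ is a homotopy sphere in $bP_{2n+2}$ by \cite{Bri}.
We use the criteria in \cite{Bri} to show that it is the standard one.

If $n$ is even,
it suffices that the characteristic polynomial $\Delta$ of the Milnor monodromy
satisfies $\Delta(-1) \equiv \pm 1 \bmod 8$.
All exponents are odd and $\Delta(1) = \pm 1$,
so $\Delta$ is a product of cyclotomic polynomials of odd order greater than one.
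Each of these takes the value $1$ at $-1$.

If $n$ is odd,
it suffices that the signature of $U$ is divisible by $8|bP_{2n+2}|$.
Writing the exponents as $a_1,\ldots,a_{n+2}$,
the signature is, up to sign,
\begin{align}
\sum_{0<k_i<a_i}
\operatorname{sgn} \sin \Big( \pi \sum_{i=1}^{n+2} \frac{k_i}{a_i} \Big).
\end{align}
Fix $k_1,\ldots,k_{n+1}$,
so that $\sum_{i \le n+1} k_i/a_i \in \frac{1}{T} \bZ$.
The summand then depends only on which of the intervals
$(b/T,(b+1)/T)$ for $0 \le b < T$
contains $k_{n+2}/p_n$.
Since
\begin{align}
\frac{k-1}{uT} < \frac{k}{uT+1} < \frac{k}{uT}
\quad \text{for } 1 \le k \le uT,
\end{align}
each interval contains exactly $u$ of these points.
The signature is therefore divisible by $u$.

Finally, the target of \eqref{eq:formal} is solvable for $\Sigma = S^{2n+1}$.
Indeed, it is an extension of a subgroup of the abelian group
$\pi_0 \Diff^+(S^{2n+1})$ by a quotient of $\pi_1(\cJ)$.
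Up to homotopy,
$\cJ$ is the space of sections of a bundle over $S^{2n+1}$
with the simply connected fiber $\mathrm{SO}(2n+1)/\mathrm{U}(n)$,
so that $\pi_1(\cJ)$ is a quotient of $\pi_{2n+2}$ of this fiber
and is abelian.
The commutator subgroup of $\Br_{a-2}$ is perfect by \cite{GL},
since $a-2 \ge 5$.
Its image under $\kappa$ thus consists of formally trivial classes.
In terms of the standard generators $b_i$,
the homomorphism $b_i \mapsto b_i b_{a-3}^{-1}$
embeds $\Br_{a-4}$, and hence $\Br_m$, in this commutator subgroup.
The Milnor fiber is a Stein filling of $\Sigma$,
and Theorem \ref{th:main} follows from Theorem \ref{th:monodromy}.

\end{document}
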